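\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[ruled,noend]{algorithm2e}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}
\newenvironment{proof}{\noindent{\em Proof:}}{\hfill$\square$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pgreedy}{{\sc Perturbed-Greedy}}
\newcommand{\bgreedy}{{\sc Backlog-Greedy}}
\newcommand{\barrier}{{\sc Barrier-Greedy}}

\title{Tight Bounds for Online Bipartite Edge Coloring and\\ Matching in Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online edge coloring of a bipartite graph $G(U,V,E)$ with $n$ vertices and maximum degree $\Delta$. The vertices of $V$ arrive in an arbitrary order, and the edges of each must be colored when it arrives. Offline, $\Delta$ colors suffice. Online, $\Delta+\Omega(\sqrt\Delta)$ colors are necessary, and the best previous algorithm we know of uses $\Delta+O(\Delta^{2/3}\log^{1/3}n)$.

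Our main result is a randomized algorithm that uses $\Delta+O(\sqrt\Delta+\log n\log\log n)$ colors with high probability. Hence the optimal number of colors is $\Delta+\Theta(\sqrt\Delta)$ whenever $(\log n\log\log n)^2\le\Delta\le\sqrt{n/2}$. Each color is a greedy matching under \emph{randomly perturbed} priorities, as in the algorithm of Aggarwal, Goel, Karande and Mehta for vertex-weighted matching, but the priority of a vertex now rises with each edge it sees. The same idea gives a $(1-1/\sqrt d)$-competitive algorithm for online matching in $d$-regular graphs, even with vertex weights. This closes the $\sqrt{\log d}$ gap between the bounds of Cohen and Wajc.
\end{abstract}

\section{Introduction}

An edge coloring splits the edges of a graph into matchings. In a bipartite graph the colors may be the periods of a timetable or the time slots of a network switch. By K\"onig's theorem, a bipartite graph of maximum degree $\Delta$ needs only $\Delta$ colors. When edges must be colored as they appear, the greedy algorithm may use $2\Delta-1$. Bar-Noy, Motwani and Naor~\cite{BMN92} showed that nothing better is possible when $\Delta$ is very small compared to the number of vertices. They conjectured that for larger $\Delta$ a randomized algorithm can come close to the offline bound. We consider their question in the arrival model of online bipartite matching~\cite{KVV90}:\\

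\noindent\textsc{\textbf{Online bipartite edge coloring:}} The input is a bipartite graph $G(U,V,E)$ on $n$ vertices with maximum degree at most $\Delta$, where $n$ and $\Delta$ are known. The vertices of $V$ arrive one by one. Each reveals its edges, which must be colored immediately and permanently so that edges with a common endpoint get different colors. The goal is to use few colors.\\

Cohen, Peng and Wajc~\cite{CPW19} proved that $\Delta+o(\Delta)$ colors suffice in this model when $\Delta=\omega(\log n)$. They also observed that $\Delta+\Omega(\sqrt\Delta)$ colors are necessary. Blikstad, Svensson, Vintan and Wajc~\cite{BSVW24a} lowered the upper bound to $\Delta+O(\Delta^{2/3}\log^{1/3}n)$, which is the best we are aware of. This left open how many extra colors an online algorithm needs.\\

\noindent{\bf Connection to online matching in regular graphs:} Color a $d$-regular graph with $d+q$ colors and keep one color, chosen at random. The result is an online matching that covers a $d/(d+q)$ fraction of the vertices in expectation. Cohen and Wajc~\cite{CW18} showed that every online matching algorithm misses an $\Omega(1/\sqrt d)$ fraction on some $d$-regular graph, and the lower bound for coloring comes from this fact. Their algorithm misses an $O(\sqrt{\log d/d})$ fraction. A coloring with $\Delta+O(\sqrt\Delta)$ colors therefore has to close their gap as well.

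\subsection{Overview of the Result}

\noindent{\bf Solution for a single color:} Our starting point is the \pgreedy\ algorithm of Aggarwal, Goel, Karande and Mehta~\cite{AGKM11}. It gives each $u\in U$ an independent uniform \emph{position} $y_u\in[0,1]$, and matches an arrival to the free neighbor whose weight $b_u$, multiplied by a decreasing function of $y_u$, is largest. Their analysis moves one position and holds the others fixed. There is then a \emph{marginal} position at which $u$ changes from matched to unmatched, and the rest of the matching changes only along an alternating path.

We keep this structure, but read $y_u$ as the time at which $u$ is due to be matched. Time is measured by the fraction of its edges that $u$ has seen. An arrival serves the neighbor that is most overdue:

\medskip
\begin{algorithm}[H]
\caption{\bgreedy\ (degree bound $d$, weights $b_u>0$)}
Give each $u\in U$ an independent uniform $y_u\in[0,1]$ and a clock $t_u=0$.\\
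\ForEach{arriving $v\in V$}{
Match $v$ to the free neighbor $u$ maximizing $b_u(t_u-y_u)$, if this value is positive.\\
Add $1/d$ to $t_u$ for every neighbor $u$ of $v$.}
\end{algorithm}
\medskip

On a regular graph this algorithm misses at most a $1/\sqrt d$ fraction of the total weight. Coloring needs more than a bound on average, since the number of colors is decided by the worst vertex on either side. We therefore change the perturbation and choose the weights afresh at each arrival, which yields a guarantee for every vertex.

\begin{theorem}\label{thm:vertex}
For every real $d\ge4$ there is a randomized online matching algorithm with the following property. On every bipartite graph of maximum degree at most $d$, each vertex $w\in U\cup V$ is matched with probability at least $\deg(w)/d-8/\sqrt d$.
\end{theorem}

We then remove such matchings from the graph one after another, one for each color. This gives our main result. Its second part is known~\cite{CW18,CPW19}, and Appendix~\ref{app:lower} reproduces a proof.

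\begin{theorem}\label{thm:main}
There is a randomized algorithm for online bipartite edge coloring that, with probability at least $1-1/n$, uses
\[
\Delta+O\!\left(\sqrt\Delta+\log n\cdot\log\Big(2+\frac{\Delta}{\log n}\Big)\right)\ \le\ \Delta+O\big(\sqrt\Delta+\log n\log\log n\big)
\]
colors. If $n\ge2\Delta^2$, every algorithm with this success probability needs $\Delta+\Omega(\sqrt\Delta)$ colors.
\end{theorem}

\noindent{\bf Remarks:} The input is fixed independently of the algorithm's random choices. All our algorithms run in polynomial time with unit-cost real arithmetic, including roots and exponentials. The number of extra colors is asymptotically smaller than in~\cite{BSVW24a} whenever $\Delta=\omega(\log n)$. It is optimal up to a constant factor for $(\log n\log\log n)^2\le\Delta\le\sqrt{n/2}$. We do not determine the optimum outside this range.

\subsection{Implications of the Result}

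\noindent{\bf Matching in regular graphs:} The explicit algorithm above attains the bound of~\cite{CW18}, up to the constant in the loss.

\begin{theorem}\label{thm:regular}
\bgreedy\ is $(1-1/\sqrt d)$-competitive for online vertex-weighted matching in $d$-regular bipartite graphs. No randomized algorithm is $(1-o(1/\sqrt d))$-competitive, even with equal weights.
\end{theorem}

\noindent{\bf Guarantees for vertices vs.\ guarantees for edges:} The colorings of~\cite{CPW19,BSVW24a} are built from matchings that contain each \emph{edge} with probability close to $1/\Delta$. Our matchings promise nothing about individual edges. An arrival is free to serve whichever neighbor has fallen behind, so errors made at earlier arrivals get corrected. Since the maximum degree of the uncolored graph is all that matters, a guarantee for vertices is enough.

\subsection{Other Related Work}

Edge coloring has also been studied when edges arrive one at a time. For random order, see~\cite{AMSZ03,BGW21}. For adversarial order, a ratio of $e/(e-1)+o(1)$ was obtained in~\cite{KLS22}, and $\Delta+o(\Delta)$ colors in~\cite{BSVW24b}. The degrees for which the latter is possible were determined in~\cite{BSVW25}. Our method uses one-sided arrivals and does not apply to these models.

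Several ingredients of our proof have earlier sources. Lemmas~\ref{lem:delete} and~\ref{lem:marginal} are the marginal-position argument of~\cite{AGKM11}, in the form given to it by Devanur, Jain and Kleinberg~\cite{DJK13}. That argument has since been extended in many directions, for example to matroid rank valuations~\cite{HJP24}. Perturbations that change over time appear in~\cite{HTWZ19,HTWZ20}. Giving each offline vertex a uniformly random turn among its edges resembles the marking algorithm of~\cite{CW18}. Coloring by repeatedly removing matchings goes back to~\cite{AMSZ03,CPW19}. Quadratic potentials for backlogs are standard in queueing~\cite{TE92}, and a reciprocal barrier is used in a different setting in~\cite{BSS12}. What we add is to apply such potentials to the marginal positions (Lemmas~\ref{lem:key} and~\ref{lem:weighted}).\\

\noindent{\bf Roadmap:} Section~\ref{sec:prelim} develops the basic lemmas and, as a warm-up, proves the positive part of Theorem~\ref{thm:regular}. Section~\ref{sec:main} proves Theorem~\ref{thm:vertex} and the upper bound of Theorem~\ref{thm:main}. The appendices contain a sampling step and the lower bounds.

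\section{Preliminaries}\label{sec:prelim}

\subsection{Problem Statement}

The graph $G(U,V,E)$ is simple, and $n=|U|+|V|\ge 2$. We call $U$ the \emph{offline} side and write $N(v)$ for the neighbors of $v\in V$. In the matching problem an arrival may be matched, at once and permanently, to one \emph{free} (so far unmatched) neighbor. With weights, the gain is the sum of $b_u$ over the matched $u\in U$. A regular bipartite graph has a perfect matching, so its optimum is $\sum_u b_u$.

Each offline vertex has an independent uniform position $y_u\in[0,1]$. Both of our matching algorithms have the following form.

\begin{definition}[Rule]
A \emph{rule} for an arrival $v$ consists of a real number $\nu$, called the \emph{reserve}, and a \emph{price function} $p_u:[0,1]\to\mathbb R\cup\{+\infty\}$ for each $u\in N(v)$. Each $p_u$ is continuous and nondecreasing, is strictly increasing where it is finite, and satisfies $p_u(0)<\infty$ and $p_u(1)\ge\nu$.

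The rule matches $v$ to the free neighbor with the lowest price $p_u(y_u)$, provided that this price is below $\nu$. Ties are broken by a fixed order on $U$.
\end{definition}

Rules may be random, but they must be independent of the positions.

\begin{definition}[$c_v$, $c_v^{-u}$]
Let $c_v$ be the minimum of $\nu$ and the prices of the neighbors that are free when $v$ arrives. The \emph{run without $u$} is obtained by deleting $u$ and keeping all rules and all other positions unchanged. Let $c_v^{-u}$ be the value of $c_v$ in that run.
\end{definition}

\subsection{Warm-up: Analysis of \bgreedy\ on Regular Graphs}

The next three lemmas hold for arbitrary rules, and we will use them again in Section~\ref{sec:main}.

\begin{lemma}\label{lem:delete}
For all positions and rules, $c_v\le c_v^{-u}$. Moreover, until $u$ is matched, the actual run and the run without $u$ make the same choices.
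\end{lemma}
\begin{proof}
Let $F$ and $F'$ be the free sets in the actual run and in the run without $u$. We show by induction that $F'\subseteq F$. Suppose the actual run matches an arrival to some $w\in F'$. Then $w$ is the arrival's first choice in $F$, hence also in $F'$, and its price is below the reserve. So both runs remove $w$, and the inclusion is preserved. In all other cases the actual run removes nothing from $F'$. The inclusion gives $c_v\le c_v^{-u}$.

As long as $F=F'\cup\{u\}$ and the actual run does not choose $u$, the two runs make the same choice, and this equality persists.
\end{proof}

\begin{definition}[Marginal position $\theta_u$]
For $u\in N(v)$, let $\tau_{uv}=\min\{y\in[0,1]: p_u(y)\ge c_v^{-u}\}$, where $p_u$ is taken from the rule of $v$. At any time, $\theta_u$ is the maximum of $\tau_{uv}$ over the neighbors $v$ of $u$ processed so far, or $0$ if there are none. When we discuss one arrival, $\theta_u$ and $\theta_u^+$ denote the values just before and just after it.
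\end{definition}

The minimum exists because $p_u(1)\ge\nu\ge c_v^{-u}$. Note that $\theta_u$ and $\theta_u^+$ do not depend on $y_u$.

\begin{lemma}\label{lem:marginal}
Fix the rules and all positions other than $y_u$. Except for finitely many values of $y_u$, an arrival $v$ adjacent to $u$ is matched to $u$ if and only if $\theta_u<y_u<\theta_u^+$. In particular, at any time $\Pr[u\text{ is matched}]=\E[\theta_u]$.
\end{lemma}
\begin{proof}
Assume that $y_u$ differs from $0$ and from every $\tau_{uv}$. If $u$ is free when $v$ arrives, then by Lemma~\ref{lem:delete} the other free vertices are those of the run without $u$. So $v$ takes $u$ if $y_u<\tau_{uv}$, and does not if $y_u>\tau_{uv}$. Hence $u$ is matched to its first neighbor $v$ with $\tau_{uv}>y_u$, if there is one.
\end{proof}

The next lemma bounds the price that an arrival pays by the prices at its neighbors' marginal positions.

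\begin{lemma}\label{lem:key}
Fix the rule of $v$, and let $0\le x\le1/|N(v)|$. Taking expectations over the positions and the earlier rules,
\[
\sum_{u\in N(v)}\E\int_{\theta_u}^{\theta_u^+}p_u(y)\,dy\ -\ \nu\Pr[v\text{ is matched}]\ \le\ x\sum_{u\in N(v)}\E\big[\min\{p_u(\theta_u^+),\nu\}-\nu\big].
\]
\end{lemma}
\begin{proof}
The position $y_u$ is uniform and independent of $(\theta_u,\theta_u^+)$. By Lemma~\ref{lem:marginal}, the expected integral for $u$ equals $\E[\,p_u(y_u)\,;\ v\text{ is matched to }u\,]$. If $v$ is matched, then $c_v$ is the price of its partner. Otherwise $c_v=\nu$. So the left side equals $\E[c_v-\nu]$.

Since $c_v-\nu\le0$ and $x|N(v)|\le1$, we have $c_v-\nu\le x\sum_{u\in N(v)}(c_v-\nu)$. Finally, for each $u\in N(v)$, Lemma~\ref{lem:delete} and $\theta_u^+\ge\tau_{uv}$ give
\[
c_v\ \le\ c_v^{-u}\ \le\ \min\{p_u(\tau_{uv}),\nu\}\ \le\ \min\{p_u(\theta_u^+),\nu\}.
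\]
\end{proof}

We can now prove the first part of Theorem~\ref{thm:regular}. \bgreedy\ uses the rule with $p_u(y)=2b_u(y-t_u)$ and $\nu=0$. Put $x=1/d$, and call $z_u=t_u-\theta_u$ the \emph{backlog} of $u$. An arrival changes the backlog of a neighbor in two steps. First $z_u$ drops to $s_u=t_u-\theta_u^+$. Then the clock advances, and the backlog becomes $z_u'=s_u+x$.

Here $\int_{\theta_u}^{\theta_u^+}p_u=b_u(s_u^2-z_u^2)$ and $p_u(\theta_u^+)=-2b_us_u$. So Lemma~\ref{lem:key} gives
\[
\sum_{u\in N(v)}b_u\E[s_u^2-z_u^2]\ \le\ -2x\sum_{u\in N(v)}b_u\E[s_u].
\]
We add $b_u\E[(z_u')^2-s_u^2]=2xb_u\E[s_u]+b_ux^2$ for each neighbor. The first-order terms cancel, leaving
\[
\sum_{u\in N(v)}b_u\E[(z_u')^2-z_u^2]\ \le\ x^2\sum_{u\in N(v)}b_u.
\]
Backlogs start at $0$ and each $u$ has $d$ neighbors, so at the end $\sum_ub_u\E[z_u^2]\le\frac1d\sum_ub_u$. At that point $t_u=1$, and Lemma~\ref{lem:marginal} shows that $u$ is free with probability $\E[z_u]$. By Cauchy--Schwarz, the expected unmatched weight is
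\[
\sum_ub_u\E[z_u]\ \le\ \Big(\sum_ub_u\Big)^{1/2}\Big(\sum_ub_u\E[z_u^2]\Big)^{1/2}\ \le\ \frac1{\sqrt d}\sum_ub_u,
\]
as claimed.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first prove Theorem~\ref{thm:vertex}. Fix $d\ge4$ and a graph of maximum degree at most $d$, and let
\[
\sigma=\frac1{\sqrt d},\qquad x=\frac{1-\sigma}{d},\qquad \phi(z)=z^2+\frac{\sigma^3}{z}\quad(z>0).
\]
The clock $t_u$ now starts at $\sigma$, and advances by $x$ after each neighbor of $u$ is processed. It never exceeds $\sigma+dx=1$. The backlog is again $z_u=t_u-\theta_u$.

\begin{definition}[Rule $\rho(\lambda)$]
Let $\lambda$ be a vector of positive weights indexed by $N(v)\cup\{v\}$. The rule $\rho(\lambda)$ has reserve $\nu=\lambda_v$ and prices
\[
p_u(y)=\begin{cases}-\lambda_u\,\phi'(t_u-y)=\lambda_u\Big(\dfrac{\sigma^3}{(t_u-y)^2}-2(t_u-y)\Big)&\text{if }y<t_u,\\[2mm]+\infty&\text{otherwise.}\end{cases}
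\]
\end{definition}

Every arrival will use a rule of this form. As in the warm-up, we write $s_u=t_u-\theta_u^+$ and $z_u'=s_u+x$. The price tends to infinity as $y$ approaches $t_u$, so $\tau_{uv}<t_u$ at every arrival. Clocks only increase, and the initial backlog is $\sigma\ge x$. This gives the following.

\begin{observation}\label{obs:range}
Always $s_u>0$ and $z_u,z_u'\in[x,1]$. On $[x,1]$ we have $0<\phi\le1+\sigma/(1-\sigma)\le2$.
\end{observation}

\subsection*{Overview of the proof}

The warm-up falls short of Theorem~\ref{thm:vertex} in two ways. First, it gives no guarantee to an online vertex, which is likely to stay unmatched if all its neighbors have tiny backlogs. The term $\sigma^3/z$ of the potential keeps backlogs away from zero. We will see that the loss of $v$ is controlled by the sum of $x^2\E[1/z_u']$ over its neighbors, which is $O(\sigma)$ as long as each of them has expected potential $O(\sigma^2)$.

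Second, the warm-up bounds only a weighted sum of potentials. But the bound holds at each arrival and for every choice of weights. A minimax argument therefore gives a distribution over rules that is good for $v$ and all its neighbors at once. This distribution is computed from the graph seen so far and never from the actual positions, so Lemmas~\ref{lem:delete}--\ref{lem:key} still apply.

Finally, each color matches a vertex of nearly maximum degree with probability about $1-O(1/\sqrt d)$, where $d$ is the current degree bound. Summed over the colors, the misses amount to $O(\sqrt\Delta)$.

\subsection*{Formal proof}

Consider an arrival $v$ with $k\ge1$ neighbors, and suppose that the distributions of the earlier rules have been fixed. Define the random variables
\begin{align*}
A_u&=\phi(z_u')-\phi(z_u)-3x^2\qquad\text{for }u\in N(v),\\
A_v&=kx-\one[v\text{ is matched}]-x^2\sum_{u\in N(v)}\frac1{z_u'}.
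\end{align*}
By Observation~\ref{obs:range} and $kx\le1$, they all lie in $[-3,3]$. Let $a(\lambda)$ be the vector of their expectations when $v$ uses the rule $\rho(\lambda)$.

\begin{lemma}\label{lem:weighted}
For every positive $\lambda$, we have $\lambda\cdot a(\lambda)\le0$.
\end{lemma}
\begin{proof}
Fix $u\in N(v)$, and write $s=s_u$ and $m_u=\min\{p_u(\theta_u^+),\nu\}$. We first show that, for every outcome,
\begin{equation}\label{eq:pointwise}
x\,m_u+\lambda_u\big(\phi(s+x)-\phi(s)\big)\ \le\ 3\lambda_ux^2+\frac{\nu x^2}{s+x}.
\end{equation}
Expanding $\phi$, the left side equals
\[
x\left(m_u+2\lambda_us-\frac{\lambda_u\sigma^3}{s(s+x)}\right)+\lambda_ux^2.
\]
The inequality $m_u\le p_u(\theta_u^+)$ says that $\lambda_u\sigma^3/s^2\ge m_u+2\lambda_us$. So the expression in parentheses is at most
\[
(m_u+2\lambda_us)\Big(1-\frac{s}{s+x}\Big)\ =\ (m_u+2\lambda_us)\frac{x}{s+x}\ \le\ \frac{\nu x}{s+x}+2\lambda_ux,
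\]
where we used $m_u\le\nu$. This proves \eqref{eq:pointwise}.

Next, $\int_{\theta_u}^{\theta_u^+}p_u=\lambda_u(\phi(s_u)-\phi(z_u))$. Hence Lemma~\ref{lem:key} reads
\begin{equation}\label{eq:service}
\sum_{u\in N(v)}\lambda_u\E[\phi(s_u)-\phi(z_u)]+\nu\big(kx-\Pr[v\text{ is matched}]\big)\ \le\ x\sum_{u\in N(v)}\E[m_u].
\end{equation}
Take expectations in \eqref{eq:pointwise}, sum over $u\in N(v)$, and add \eqref{eq:service}. The terms $x\E[m_u]$ cancel. Since $s_u+x=z_u'$ and $\nu=\lambda_v$, what remains is $\sum_u\lambda_u\E[A_u]+\lambda_v\E[A_v]\le0$.
\end{proof}

We carry out the minimax step with multiplicative weights, in the manner of~\cite{FS99}. We need the following standard bound~\cite[Theorem 2.2]{CL06}. Let $K\ge2$, let $g^1,\dots,g^T\in[-3,3]^K$ be any vectors, and let $\beta=\frac13\sqrt{(\ln K)/T}$. Let $\lambda^r$ be the probability vector with $\lambda_i^r\propto\exp(\beta\sum_{j<r}g_i^j)$. Then
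\begin{equation}\label{eq:hedge}
\max_i\frac1T\sum_{r=1}^Tg_i^r\ \le\ \frac1T\sum_{r=1}^T\lambda^r\cdot g^r+5\sqrt{\frac{\ln K}{T}}.
\end{equation}

\begin{algorithm}[H]
\caption{\barrier\ (degree bound $d$)}
Give each $u\in U$ an independent uniform $y_u\in[0,1]$ and a clock $t_u=\sigma$. Let $\eta=x^2/3$.\\
\ForEach{arriving $v\in V$ with $k\ge1$ neighbors}{
Let $K=k+1$ and $T=\lceil25\eta^{-2}\ln K\rceil$.\\
\For{$r=1,\dots,T$}{Form $\lambda^r$ from $g^1,\dots,g^{r-1}$ as above, and compute an estimate $g^r\in[-3,3]^K$ of $a(\lambda^r)$.}
Pick $r\in\{1,\dots,T\}$ uniformly at random and apply the rule $\rho(\lambda^r)$ to $v$.\\
Add $x$ to $t_u$ for every $u\in N(v)$.}
\end{algorithm}
\medskip

The estimates come from simulations that use their own random bits. They never look at the actual positions or at the indices $r$ actually picked. Call an estimate \emph{accurate} if each coordinate is within $\eta$ of its true value. Appendix~\ref{app:sampling} shows how to make all the estimates accurate with probability at least $1-\sigma/2$.

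Until the end of Claim~\ref{claim:match}, we condition on an outcome of the simulations in which all estimates are accurate. Each arrival then has a fixed distribution over rules. It draws from this distribution independently of the positions and of the other arrivals.

\begin{claim}\label{claim:mix}
At every arrival $v$, we have $\E[A_i]\le x^2$ for all $i\in N(v)\cup\{v\}$.
\end{claim}
\begin{proof}
Lemma~\ref{lem:weighted} and accuracy give $\lambda^r\cdot g^r\le\eta$ for every $r$. By \eqref{eq:hedge} and the choice of $T$, we get $\frac1T\sum_rg_i^r\le2\eta$ for every $i$. Using accuracy again, $\E[A_i]=\frac1T\sum_ra_i(\lambda^r)\le3\eta=x^2$.
\end{proof}

\begin{claim}\label{claim:match}
Every vertex $w$ is matched with probability at least $\deg(w)/d-7.5\sigma$.
\end{claim}
\begin{proof}
Initially $\phi(z_u)=2\sigma^2$. By Claim~\ref{claim:mix}, each of the at most $d$ neighbors of $u$ raises $\E[\phi(z_u)]$ by at most $4x^2$. Since $dx^2\le\sigma^2$, we have $\E[\phi(z_u)]\le6\sigma^2$ at all times. The two terms of $\phi$ then give
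\begin{equation}\label{eq:moments}
\E[z_u]\le\sqrt6\,\sigma\qquad\text{and}\qquad\E[1/z_u]\le6/\sigma.
\end{equation}
Let $k=\deg(w)$, and note that $kx\ge k/d-\sigma$. If $w\in U$, then by Lemma~\ref{lem:marginal} it is matched with probability
\[
\E[\theta_w]\ =\ \sigma+kx-\E[z_w]\ \ge\ k/d-\sqrt6\,\sigma.
\]
If $w\in V$, we may assume $k\ge1$. Combining $\E[A_w]\le x^2$ with \eqref{eq:moments}, applied just after $w$ is processed, gives
\[
\Pr[w\text{ is matched}]\ \ge\ kx-kx^2\cdot\frac6\sigma-x^2\ \ge\ \frac kd-\sigma-6\sigma-\frac\sigma8.
\]
Here we used $kx^2\le\sigma^2$ and $x^2\le\sigma^4\le\sigma/8$.
\end{proof}

Inaccurate estimates lower these probabilities by at most $\sigma/2$. This proves Theorem~\ref{thm:vertex}.

\medskip
We turn to the coloring. Set
\[
L=6\ln n,\qquad D=\max\{8L,4096\},\qquad\varepsilon(d)=\frac{16}{\sqrt d}+\frac{2L}{d},
\]
so that $\varepsilon(d)\le1/2$ for $d\ge D$. Let $d_1=\Delta+L$. As long as $d_i\ge D$, let $d_{i+1}=d_i-1+\varepsilon(d_i)$. Let $m\ge0$ be the number of terms with $d_i\ge D$, so that $d_{m+1}<D$.

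\medskip
\begin{algorithm}[H]
\caption{\sc Peel-and-Color}
Start independent copies $1,\dots,m$ of \barrier, where copy $i$ has degree bound $d_i$.\\
\ForEach{arriving $v\in V$}{
\For{$i=1,\dots,m$}{Present $v$, with its edges that are still uncolored, to copy $i$. If the copy matches an edge, give that edge color $i$.}
Give each remaining edge of $v$ the smallest color above $m$ that is unused at both its ends.}
\end{algorithm}
\medskip

If some vertex would exceed degree $d_i$ in the input of copy $i$, that copy stops matching for good. The coloring is always proper.

Let $G_i$ be the graph of the edges that receive none of the colors $1,\dots,i-1$. It is the input of copy $i$. It is determined by $G$ and the random choices of copies $1,\dots,i-1$, because no copy is affected by a later one. So once we condition on those choices, copy $i$ faces a fixed input, and Theorem~\ref{thm:vertex} applies whenever $G_i$ has maximum degree at most $d_i$.

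\begin{lemma}\label{lem:degree}
With probability at least $1-1/n$, the graph $G_{m+1}$ has maximum degree at most $d_{m+1}$.
\end{lemma}
\begin{proof}
This is trivial for $m=0$, so assume $m\ge1$. Let $\mathcal E_i$ be the event that $G_j$ has maximum degree at most $d_j$ for all $j\le i$, with $\mathcal E_0$ always true. Fix a vertex $w$, and define its \emph{gap} $h_i=d_i-\deg_{G_i}(w)$. Then $h_1\ge L$, and
\[
h_{i+1}=h_i+\varepsilon(d_i)-\one[w\text{ is not matched by copy }i].
\]
Condition on the choices of copies $1,\dots,i-1$, and suppose that $\mathcal E_i$ holds. By Theorem~\ref{thm:vertex}, copy $i$ misses $w$ with probability at most $q=h_i/d_i+8/\sqrt{d_i}$. If $h_i\le L$, then $2q\le\varepsilon(d_i)$, and the conditional expectation of $e^{-h_{i+1}}$ is at most
\[
e^{-h_i-\varepsilon(d_i)}\big(1+(e-1)q\big)\ \le\ e^{-h_i-\varepsilon(d_i)+2q}\ \le\ e^{-h_i}.
\]
If instead $h_i>L$, then $e^{-h_{i+1}}\le e^{1-L}$ always. Thus the variables $X_i=\one[\mathcal E_{i-1}]\,e^{-h_i}$ satisfy $\E[X_{i+1}]\le\E[X_i]+e^{1-L}$. Since $X_1\le e^{-L}$, we obtain $\E[X_i]\le i\,e^{1-L}$.

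If $\mathcal E_{m+1}$ fails, then $X_i>1$ for some vertex $w$ and some $i\le m+1$. By Markov's inequality and a union bound, this has probability at most $n(m+1)^2e^{1-L}$. Each step lowers $d_i$ by at least $1/2$. We may assume $\Delta\le n$, and $L\le3n$, so $m+1\le2d_1\le8n$. The probability is therefore at most $64e/n^3$. This is less than $1/n$, because $m\ge1$ forces $4n\ge d_1\ge4096$.
\end{proof}

It remains to count the colors. In the event of Lemma~\ref{lem:degree}, the greedy step uses at most $2D=O(L)$ colors. To bound $m$, assume $m\ge1$ and sum the recurrence for $d_i$:
\[
m\ =\ d_1-d_{m+1}+\sum_{i=1}^m\varepsilon(d_i).
\]
The function $\varepsilon$ is decreasing, each interval $[d_{i+1},d_i]$ has length at least $1/2$, and $d_{m+1}\ge D-1\ge L$. Hence
\[
\sum_{i=1}^m\varepsilon(d_i)\ \le\ 2\int_L^{d_1}\varepsilon(s)\,ds\ \le\ 64\sqrt{\Delta+L}+4L\ln\Big(1+\frac\Delta L\Big).
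\]
So the total number of colors is $\Delta+O\big(\sqrt\Delta+L\log(2+\Delta/L)\big)$. The last term is $O(L\log L)$ if $\Delta\le L^4$, and $O(\sqrt\Delta)$ otherwise. This proves the upper bound of Theorem~\ref{thm:main}.\hfill$\square$

\medskip
\noindent\textbf{Remark:} Both sides of the graph push toward the same scale. Suppose backlogs are typically of size $z$. An offline vertex then loses about $z$, while the bound on the loss of an online vertex is about $dx^2/z\approx1/(dz)$. The two are equal at $z=1/\sqrt d$, and the coefficient $\sigma^3$ places the minimum of $\phi$ at this scale.

\begin{thebibliography}{BSVW24b}

\bibitem[AGKM11]{AGKM11} G. Aggarwal, G. Goel, C. Karande and A. Mehta. Online vertex-weighted bipartite matching and single-bid budgeted allocations. \emph{SODA}, 2011. arXiv:1007.1271.

\bibitem[AMSZ03]{AMSZ03} G. Aggarwal, R. Motwani, D. Shah and A. Zhu. Switch scheduling via randomized edge coloring. \emph{FOCS}, 2003.

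\bibitem[BGW21]{BGW21} S. Bhattacharya, F. Grandoni and D. Wajc. Online edge coloring algorithms via the nibble method. \emph{SODA}, 2021.

\bibitem[BMN92]{BMN92} A. Bar-Noy, R. Motwani and J. Naor. The greedy algorithm is optimal for on-line edge coloring. \emph{Information Processing Letters}, 44(5), 1992.

\bibitem[BSS12]{BSS12} J. Batson, D. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM Journal on Computing}, 41(6), 2012.

\bibitem[BSVW24a]{BSVW24a} J. Blikstad, O. Svensson, R. Vintan and D. Wajc. Simple and asymptotically optimal online bipartite edge coloring. \emph{SOSA}, 2024.

\bibitem[BSVW24b]{BSVW24b} J. Blikstad, O. Svensson, R. Vintan and D. Wajc. Online edge coloring is (nearly) as easy as offline. \emph{STOC}, 2024.

\bibitem[BSVW25]{BSVW25} J. Blikstad, O. Svensson, R. Vintan and D. Wajc. Online edge coloring: sharp thresholds. \emph{FOCS}, 2025.

\bibitem[CL06]{CL06} N. Cesa-Bianchi and G. Lugosi. \emph{Prediction, Learning, and Games}. Cambridge University Press, 2006.

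\bibitem[CPW19]{CPW19} I. R. Cohen, B. Peng and D. Wajc. Tight bounds for online edge coloring. \emph{FOCS}, 2019.

\bibitem[CW18]{CW18} I. R. Cohen and D. Wajc. Randomized online matching in regular graphs. \emph{SODA}, 2018.

\bibitem[DJK13]{DJK13} N. Devanur, K. Jain and R. Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. \emph{SODA}, 2013.

\bibitem[FS99]{FS99} Y. Freund and R. Schapire. Adaptive game playing using multiplicative weights. \emph{Games and Economic Behavior}, 29, 1999.

\bibitem[HJP+24]{HJP24} D. Hathcock, B. Jin, K. Patton, S. Sarkar and M. Zlatin. The online submodular assignment problem. \emph{FOCS}, 2024. arXiv:2401.06981.

\bibitem[HTWZ19]{HTWZ19} Z. Huang, Z. G. Tang, X. Wu and Y. Zhang. Online vertex-weighted bipartite matching: beating $1-1/e$ with random arrivals. \emph{ACM Transactions on Algorithms}, 15(3), 2019.

\bibitem[HTWZ20]{HTWZ20} Z. Huang, Z. G. Tang, X. Wu and Y. Zhang. Fully online matching II: beating Ranking and Water-filling. \emph{FOCS}, 2020.

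\bibitem[KLS+22]{KLS22} J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney and J. Tarnawski. Online edge coloring via tree recurrences and correlation decay. \emph{STOC}, 2022.

\bibitem[KVV90]{KVV90} R. Karp, U. Vazirani and V. Vazirani. An optimal algorithm for on-line bipartite matching. \emph{STOC}, 1990.

\bibitem[TE92]{TE92} L. Tassiulas and A. Ephremides. Stability properties of constrained queueing systems and scheduling policies for maximum throughput in multihop radio networks. \emph{IEEE Transactions on Automatic Control}, 37(12), 1992.

\end{thebibliography}

\appendix

\section{Computing the Estimates}\label{app:sampling}

Let $v$ be the $\ell$-th arrival. The algorithm has stored, for each earlier arrival, its edges and its list of weight vectors. To estimate $a(\lambda)$, it repeats the following experiment.
\begin{enumerate}
\item Draw fresh positions for the offline vertices seen so far.
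\item Draw a fresh rule for each earlier arrival from its stored list, and use $\rho(\lambda)$ for $v$.
\item Perform the resulting run, and also the run without $u$ for each $u\in N(v)$.
\item Compute the numbers $\tau_{uv'}$ for these $u$, each by solving at most one cubic equation, and from them the variables $A_i$.
\end{enumerate}
This produces an unbiased sample of $a(\lambda)$ with coordinates in $[-3,3]$. The estimate is the average of
\[
M=\big\lceil18\eta^{-2}\ln(8KT\ell^2/\sigma)\big\rceil
\]
independent samples. Given all earlier simulations, Hoeffding's inequality shows that one coordinate errs by more than $\eta$ with probability at most $2e^{-M\eta^2/18}\le\sigma/(4KT\ell^2)$. There are $KT$ coordinates to estimate at this arrival. So the probability that any estimate is ever inaccurate is at most $\sum_{\ell\ge1}\sigma/(4\ell^2)<\sigma/2$.

Since $\sigma\le1/2$, we have $1/\eta\le12d^2$. Hence $T$ and $M$ are polynomial in $d$ and $\log\ell$. The coloring algorithm runs $O(n)$ copies, each with $d=O(n)$, so it takes polynomial time.

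\section{A Lower Bound for Randomized Algorithms}\label{app:lower}

For completeness we prove the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:regular}, which are due to~\cite{CW18,CPW19}.

Let $d\ge2$ and $k=\lceil d/2\rceil$. Arrange $d^2$ offline vertices in a $d\times d$ array. First, for each row, $d-k$ vertices arrive that are adjacent to the whole row. Next, each row is permuted independently and uniformly at random. Finally, for each column of the permuted array, $k$ vertices arrive that are adjacent to the whole column. The graph is simple and $d$-regular, and has $2d^2$ vertices.

Fix a deterministic matching algorithm. After the first phase, each row has at least $k$ free vertices. A column receives one uniformly random vertex from each row, independently. So its number of free vertices stochastically dominates $X\sim\mathrm{Bin}(d,k/d)$, and at most $k$ of them can be matched later. Since $\E[X]=k$ and $1/2\le k/d\le2/3$, the expected number of vertices left free in the column is at least
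\[
\E[\max\{X-k,0\}]\ =\ \tfrac12\,\E\big|X-\E[X]\big|\ \ge\ \gamma\sqrt d
\]
for an absolute constant $\gamma>0$. By Yao's principle, no randomized algorithm has a competitive ratio above $1-\gamma/\sqrt d$ on $d$-regular graphs.

Now take $d=\Delta$, and add isolated vertices to reach $n\ge2\Delta^2$ vertices. Suppose an algorithm uses at most $\Delta+q$ colors with probability at least $1-1/n$. Number its colors in order of first use, and output the edges of one color chosen uniformly in advance from the first $\Delta+q$. This is an online matching algorithm, and its competitive ratio on these graphs is at least
\[
\Big(1-\frac1n\Big)\frac{\Delta}{\Delta+q}\ \ge\ 1-\frac1n-\frac q\Delta.
\]
Comparing the two bounds gives $q\ge\gamma\sqrt\Delta-\Delta/n=\Omega(\sqrt\Delta)$.

\end{document}
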